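\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\eps}{\epsilon}
\newcommand{\qed}{\hfill $\Box$ \vspace{2ex}}

\begin{document}

\begin{center}
{\Large A Lower Bound on the Size Exponent for \\
Loop-Weighted Walk in Two Dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Loop-weighted walk gives a path in $\Z^2$ a factor $\lambda$ for each loop
removed by chronological loop erasure. It is simple random walk when
$\lambda=1$ and self-avoiding walk when $\lambda=0$. We prove that it is
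superdiffusive for all $\lambda<1$ sufficiently close to one: with high
probability a walk of $n$ steps has diameter at least
$n^{1/2+c\sqrt{1-\lambda}}$. The square root agrees with the prediction of
Nienhuis. We also show that the critical walk is transient and that its
two-point function has an anomalous dimension of order $\sqrt{1-\lambda}$. The
proof uses a fermionic renormalization group in arbitrary domains, which
contracts near the boundary because of the discrete Beurling estimate.
\end{abstract}

\section{Introduction}

Loop-weighted walk is a self-interacting walk defined by loop erasure. Let
$\omega$ be a nearest neighbor path in $\Z^2$. Follow $\omega$, and each time
it steps onto its current loop erasure, erase the cycle that has been formed.
Let $N(\omega)$ be the number of cycles erased; an immediate reversal counts as
a cycle. For $0\le\lambda\le1$ and paths of $n$ steps starting at the origin,
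set
\[ c_n=\sum_\omega\lambda^{N(\omega)},\qquad
   \Prob_n(\omega)=\lambda^{N(\omega)}/c_n . \]
If $\lambda=1$, the path is a simple random walk and its erasure is the
loop-erased random walk (LERW). If $\lambda=0$, both are the usual
self-avoiding walk.

The LERW was introduced as a tractable substitute for the self-avoiding walk,
and in the plane it is now well understood. Lawler \cite{Law99} used the
discrete Beurling estimate to show that its growth exponent exceeds one,
Kenyon \cite{Ken} showed that the exponent is $5/4$, and Lawler, Schramm, and
Werner \cite{LSW} found the scaling limit. Much less is known once loops are
penalized. The self-avoiding walk on $\Z^2$ is sub-ballistic \cite{DH,APPP},
but it has not been shown to be superdiffusive. On the honeycomb lattice,
where the model is integrable, the exponent $3/4$ has recently been announced
\cite{OAI}. Helmuth \cite{Hel} studied the loop-weighted walk for general
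$\lambda$ and proved that it is diffusive in high dimensions.

Helmuth also identified the walk with a loop $O(-2\lambda)$ model; see
\cite{WF,HS} for the case $\lambda=1$. The nonrigorous formulas of Nienhuis
\cite{Nie} therefore predict that in two dimensions the diameter is of order
$n^{\nu}$, where $\nu$ increases continuously from $1/2$ to $3/4$ as $\lambda$
decreases from one to zero, and
\begin{equation} \label{nienhuis}
 \nu=\frac12+\frac{\sqrt{2(1-\lambda)}}{4\pi}+O(1-\lambda).
\end{equation}
We know of no earlier proof that $\nu>1/2$ on $\Z^2$ for any value of
$\lambda$. In this paper we prove this on an interval of values, with a gain of
the order given by (\ref{nienhuis}). We write $\eps=1-\lambda$.

\begin{theorem} \label{thm1}
There exist $c,\eps_0>0$ such that if $0<\eps<\eps_0$, then for all
sufficiently large $n$,
\[ \Prob_n\{\diam(\omega)\le n^{1/2+c\sqrt\eps}\}\le\exp\{-n^{c\sqrt\eps}\}. \]
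\end{theorem}

Let $z_c$ be the radius of convergence of $\sum c_nz^n$. For $D\subset\Z^2$,
let $G_D(x,y)$ be the sum of $z^{|\omega|}\lambda^{N(\omega)}$ over all paths
in $D$ from $x$ to $y$.

\begin{theorem} \label{thm2}
There exist $c,C,\eps_0>0$ such that if $0<\eps<\eps_0$ and $z=z_c$, then
$G_{\Z^2}(0,0)<\infty$, and for every square $\Lambda$ with $n^2$ points,
\[ c\,n^{-C\sqrt\eps}\le n^{-4}\sum_{x,y\in\Lambda}G_\Lambda(x,y)
   \le C\,n^{-c\sqrt\eps}. \]
\end{theorem}

For simple random walk the first quantity is infinite and the second is of
order one. The method is perturbative and does not reach $\lambda=0$. We do not
obtain the constant in (\ref{nienhuis}) or an upper bound on the diameter.

The idea of the proof is as follows. At $\lambda=1$ the partition function is
a determinant, that is, a Gaussian integral over anticommuting variables.
Lowering $\lambda$ adds a gas of cycles, each of which has weight $\eps$ and
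carries a Dirichlet condition. The cycles occur on all scales, and we add them
one scale at a time. Since a long cycle acts as a boundary for all shorter
scales, we must control the model in every domain whose complement consists of
large connected sets. The Beurling estimate makes this possible. We never
compute the weight of a long cycle. Instead, positivity shows that the total
weight of the cycles of one scale near a given place is bounded above and
below. These cycles feed a quartic coupling $g$, which evolves roughly by
\[ \frac{dg}{d\log r}=-\frac{3}{2\pi}g^2+(\mbox{a term comparable to }\eps) \]
at distance $r$. Hence $g$ settles at order $\sqrt\eps$, and it changes the
exponents by the same order.

Several ingredients are borrowed. The block spin transformation follows
Gaw\c{e}dzki and Kupiainen \cite{GK}, and the use of random walk expansions to
localize it follows Ba{\l}aban \cite{Bal}. The quartic term, its relation to
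spanning forests, and the perturbative coefficient $3/2\pi$ appear in
Caracciolo, Jacobsen, Saleur, Sokal, and Sportiello \cite{CJSSS}. A rigorous
renormalization group for those forests in $d\ge3$ is given in \cite{BCH}.
Cardy and Hamber \cite{CH} used a flow of the same form to explain the square
root singularity of the $O(n)$ model at $n=2$. Detecting loops by a change of
signs along a half line is familiar from the study of LERW \cite{Law14}.

The paper is organized as follows. Section \ref{cyclesec} gives the fermionic
representation and Section \ref{localsec} the norms. Section \ref{freesec}
contains the random walk estimates. These are used in Section \ref{scalesec}
to construct one step of the renormalization group, whose leading coefficients
are found in Section \ref{forestsec}. Section \ref{longsec} adds the cycles and
iterates, and Section \ref{walksec} proves the theorems.

Distances are measured in the supremum norm, and
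$\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$. We write $\Delta_D$ for this operator
with Dirichlet conditions off $D$. Constants $c,C$ are positive, may vary from
one occurrence to the next, and never depend on the scale or the domain. They
depend on $\eps$ only if this is shown by a subscript.

\section{Cycles and Fermions} \label{cyclesec}

A {\em cycle} $\gamma$ is an oriented, unrooted, self-avoiding polygon. An edge
traversed back and forth is a cycle of length two. Given a cutoff $\ell$, let
$\lambda_\gamma=\lambda$ if $\diam(\gamma)\le\ell$ and $\lambda_\gamma=1$
otherwise. Write $z=1/(4+m)$, and for finite $D$ let
\[ Z(D)=z^{-|D|}\sum_{\cC}\prod_{\gamma\in\cC}(-\lambda_\gamma z^{|\gamma|}), \]
where $\cC$ ranges over the sets of vertex-disjoint cycles in $D$.

We need two known facts. The first concerns hard-core gases
\cite[Section 2]{SS}. A {\em cluster} is a multiset of cycles which is
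connected under intersection. As a power series in the activities
$\lambda_\gamma z^{|\gamma|}$, the function $-\log[z^{|D|}Z(D)]$ is a sum over
the clusters in $D$, with nonnegative coefficients that do not depend on $D$.
We call each term the {\em mass} of its cluster. For nonnegative activities,
the series converges if they can be joined to zero by a path of nonnegative
activities along which $Z(D)\ne0$. We call $D$ {\em subcritical} when it
converges. In that case, for $A\subset D$,
\begin{equation} \label{w}
 w_D(A):=\frac{Z(D\setminus A)}{Z(D)}
 =z^{|A|}\exp\{\mbox{mass of the clusters in $D$ that meet $A$}\}.
\end{equation}
Thus $w_D(A)$ increases with $D$ and $z$, and it is submultiplicative over
disjoint sets $A$. Its absolute value does not increase if $z$ or the
activities are multiplied by complex numbers of modulus at most one.

The second fact is Viennot's theorem \cite{Vie}; see also \cite{Hel}. If $D$ is
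subcritical and $\diam(D)\le\ell$, then
\begin{equation} \label{viennot}
 z\,G_D(x,y)=\sum_\omega w_D(\omega),
\end{equation}
where the sum is over self-avoiding paths in $D$ from $x$ to $y$. In
particular, $\log G_D(x,x)$ is the mass of the clusters in $D$ containing $x$.

Let $\phi_x,\bar\phi_x$, $x\in D$, be anticommuting variables, with the
integral normalized so that $\int e^{-\bar\phi K\phi}=\det K$. Inserting
$1_A=\prod_{x\in A}\phi_x\bar\phi_x$ deletes the rows and columns in $A$.
Expanding determinants in cycles and writing $-\lambda=-1+\eps$, we get
\begin{equation} \label{fermion}
 Z(D)=\int Z_0(D;\phi),\qquad
 Z_0(D;\phi)=\exp\Big\{-\bar\phi(m-\Delta_D)\phi
   +\eps\sum_{\gamma\subset D,\ \diam(\gamma)\le\ell}1_\gamma\Big\}.
\end{equation}
In the same way, the right side of (\ref{viennot}) equals
$Z(D)^{-1}\int\phi_x\bar\phi_yZ_0(D;\phi)$.

In one place we will need {\em twisted} domains. Let $o=(-\frac12,-\frac12)$.
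To twist $D$, change the sign of the entries of $\Delta_D$ on the edges that
cross the vertical half line above $o$, and define $Z(D)$ by (\ref{fermion}).
If every cycle in $D$ surrounding $o$ has diameter greater than $\ell$, the
only effect is to change $\lambda_\gamma$ from $1$ to $-1$ for these cycles.

\section{Local Expansions} \label{localsec}

In this section we define the norms. We will choose large integers $M$ and
$L$ and a large number $h$, in that order. Let
\[ \rho_j=L^j,\qquad \ell_j=M\rho_j,\qquad a=M^{-2}. \]
The {\em blocks} of level $j$ are the sets $\rho_j(x+[0,1)^2)\cap\Z^2$, which
we index by $x\in\Z^2$. A {\em $j$-domain} is a finite set $D$ such that every
connected component of $\Z^2\setminus D$ has diameter greater than $\ell_j$. It
is allowed to be twisted if it does not meet $[-10\ell_j,10\ell_j]^2$.

Each block $x$ carries anticommuting variables $\xi_x,\bar\xi_x$. All our
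monomials will have equally many barred and unbarred variables. For a
polynomial $F$, let $|F|$ be the sum of the absolute values of its
coefficients, with those of degree $k$ multiplied by $h^k$. Then
$|FF'|\le|F||F'|$.

A {\em polymer} $Y$ is a finite connected set of blocks. Let $|Y|$ be the
number of its blocks and $[Y]$ the smallest rectangle containing it. A {\em
local family} $F$ assigns to each polymer $Y$ and domain $D$ a polynomial
$F_Y(D)$ in the variables of $Y$, depending only on $D\cap Y$ and on whether
$D$ is twisted. For untwisted domains the assignment commutes with block
translations. If $o\notin[Y]$, the twist can be undone in $[Y]$ by changing the
sign of the variables on one side of the half line; we require that this change
relates the twisted and untwisted values of $F_Y$. All the constructions below
preserve these properties. We write $F(D)=\sum_YF_Y(D)$ and
\[ \|F\|_r=\sup_x\sum_{Y\ni x}e^{r|Y|}\sup_D|F_Y(D)|. \]
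We use the cluster expansion in the following form.

\begin{lemma} \label{cluster}
For each $r>0$ there is a $c(r)>0$ with the following property. Suppose that
each $i$ in a countable set has a polymer $Y_i$ and a weight $u_i\ge0$, and
\[ \sup_x\sum_{i:\,Y_i\ni x}u_ie^{2r|Y_i|}\le c(r). \]
For finite $I$, let $\Phi(I)$ be a polynomial depending only on the variables
and the domain in $Y_I=\bigcup_{i\in I}Y_i$. Assume that $\Phi(\emptyset)=1$,
that $|\Phi(I)|\le\prod_{i\in I}u_i$, and that
$\Phi(I\cup I')=\Phi(I)\Phi(I')$ when $Y_I\cap Y_{I'}=\emptyset$. Then
$\log\sum_I\Phi(I)$ is the sum of a local family $F$ with $\|F\|_r\le1$.
Analytic dependence on parameters is preserved.
\end{lemma}

{\bf Proof.} Split $I$ into groups that are connected under overlap. Summing
over a spanning tree of a group, from the leaves inward, shows that
$\sum e^{3r|Y_I|/2}\prod_{i\in I}u_i\le2c(r)$ for small $c(r)$, where the sum
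is over connected $I$ with $x\in Y_I$. So $\sum_I\Phi(I)$ is a polymer gas with
activities in a commutative Banach algebra, and their norms satisfy the
condition of Koteck\'y and Preiss \cite{KP}. Let $F_Y$ be the sum of the terms
of its cluster expansion whose polymers have union $Y$. \qed

\section{The Free Field near a Connected Set} \label{freesec}

In this section we prove the estimates for simple random walk. The constants do
not depend on $L$ or $h$. Standard facts about Green's functions and the
Harnack inequality can be found in \cite{LL}. The discrete Beurling estimate
\cite{Kes,LL} says that a walk started at distance $d$ from a connected set of
diameter at least $R$ travels distance $R/2$ without hitting the set with
probability at most $C(d/R)^{1/2}$.

\begin{lemma} \label{reg}
Suppose that every component of $\Z^2\setminus D$ has diameter at least $R$.
Suppose that on a square of radius $2R$ we have $|f|\le1$, $f=0$ off $D$, and
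$|\Delta f|\le R^{-2}$ on $D$. Then the following hold on the concentric square
of radius $R$.

(a) $|f(x)-f(y)|\le C(|x-y|/R)^{1/2}$.

(b) Let $f_b$ be the average of $f$ over a block $b$ of side $\rho\le R$. For
$t\ge1$, the sum of $f_b^2$ over the blocks within distance $t\rho$ of
$\Z^2\setminus D$ is at most $Ct^5(\rho/R)^{1/2}$.

(c) If $D=\Z^2$, then $|\nabla f|\le C/R$ and
$|f(x+d)-f(x)-d\cdot\nabla f(x)|\le C(|d|/R)^{3/2}$.
\end{lemma}

{\bf Proof.} Part (c) follows from the difference estimates for the Green's
function. For (a), start a walk at distance $d$ from $\Z^2\setminus D$, and stop
it when it leaves $D$ or has traveled distance $R/2$. The Beurling estimate,
summed over dyadic scales, bounds the expected time by $CR^2(d/R)^{1/2}$. Hence
$|f|\le C(d/R)^{1/2}$ on the square of radius $3R/2$. Together with the
interior gradient estimate this gives (a).

For (b) we may assume $t\rho\le R/10$. Let $s=C(t\rho/R)^{1/2}$, so that
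$|f|\le s$ within distance $10t\rho$ of $\Z^2\setminus D$. Let $f^s$ be $f$
truncated at $\pm s$. Let $\chi$ be a cutoff which is one on the square of
radius $3R/2$, vanishes outside radius $7R/4$, and has $|\nabla\chi|\le C/R$.
By the Caccioppoli inequality, $\sum|\nabla f|^2\le C$ on its support. Summing
$\chi f^s\Delta f$ by parts gives
\[ \sum\chi\,|\nabla f^s|^2\le Cs . \]
Around each block in (b), the square of radius $3t\rho$ contains a connected
set of zeros of $f$ of diameter at least $t\rho$. By the Poincar\'e inequality,
$f_b^2$ is at most $Ct^2$ times the sum of $|\nabla f^s|^2$ over this square.
Each edge is counted at most $Ct^2$ times, and (b) follows. \qed

Fix $j\ge1$ and let $\rho=\rho_j$. Let $Q_jf(b)$ be the average of $f$ over the
block $b$, and let $P=\rho^2Q_j^TQ_j$ be the projection onto functions that are
constant on blocks. Functions on $D$ are extended by zero. For a $j$-domain $D$
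define, as an operator on $D$,
\[ \cG=\cG_j=(-\Delta_D+a\rho^{-2}P)^{-1}. \]
Let $b^*$ and $b^+$ be the sets of blocks at distance at most $6$ and at most
$M$ from $b$. If $D$ is twisted and meets $b^+$, then $o\notin b^+$, and we undo
the twist there before taking differences.

\begin{lemma} \label{green}
There exist $M\ge100$, $\kappa>0$, and $C$ such that the following hold.

(a) Let $b,y$ be blocks, and let $f$ be a fixed function with $|f|\le1$
supported in $y$. On $b^*$ we can write $\rho^{-2}\cG f=\sum_Yf_Y$, over
polymers $Y$ containing $b^*$ and $y$. Here $f_Y$ depends only on $D\cap Y$,
vanishes off $D$, and satisfies $|f_Y|\le q$ and $|\Delta f_Y|\le q\rho^{-2}$
on $D\cap b^*$. The numbers $q=q(b,y,Y)$ do not depend on $D$ or $f$, and
$\sum_{y,Y}q\,e^{6\kappa|Y|}\le C$.

(b) $|\cG(x,y)|\le C[1+\log_+(\rho/(1+|x-y|))]$.

(c) $\log\det\cG^{-1}=\sum_bn_b(D)+F(D)$, where $n_b(D)$ depends only on
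$D\cap b^+$, and $F$ is a local family of numbers with $\|F\|_{2\kappa}\le C$.
The terms whose block or polymer misses $D$ vanish.
\end{lemma}

{\bf Proof.} Let $G=(-\Delta_D+a\rho^{-2})^{-1}$, which is a sum over paths of
a killed walk. For $x\in b^+$, let $G_Y(x,y)$ be the contribution of the paths
for which the union of $b^+$ and the visited blocks is $Y$. Let
$\hat G_Y\ge|G_Y|$ be the same quantity for the untwisted plane.

The number of blocks visited in $n$ steps has exponential moments at most
$\exp\{C\kappa(1+n/\rho^2)\}$ for small $\kappa$. We apply this to the two
halves of a bridge, and use the Cauchy--Schwarz inequality and the Gaussian
bound on transition probabilities. If $\kappa$ is a small multiple of $M^{-2}$,
we get for $x\in b$,
\begin{equation} \label{major}
 \sum_Ye^{6\kappa|Y|}\hat G_Y(x,y)\le
 C\Big[1+\log_+\frac{M\rho}{1+|x-y|}\Big]e^{-c|x-y|/M\rho},
\end{equation}
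with constants independent of $M$.

Now $\cG=G\sum_{k\ge0}U^k$, where $U=a\rho^{-2}(1-P)G$. For $x\in b$, define
$U_Y(x,y)$ by using $G_Y$ in place of $G$. If $Y\ne b^+$, then $G_Y(\cdot,y)$
and $\hat G_Y(\cdot,y)$ are harmonic for their killed walks in the interior of
$b^+$. If $Y=b^+$, they are harmonic except at $y$. By Lemma \ref{reg}(a) and
the Harnack inequality,
\[ |U_Y(x,y)|\le Ca\rho^{-2}\,[\min(M,|x-y|/\rho)]^{-1/2}\,\hat G_Y(x,y),
   \qquad |x-y|\ge10\rho . \]
For $|x-y|<10\rho$ we bound the two terms of $1-P$ separately. With
(\ref{major}) this gives
\[ \sum_{b',Y}e^{6\kappa|Y|}\sup_{D,\,x\in b}\ \sum_{y\in b'}|U_Y(x,y)|
   \le CM^{-1/2}. \]
Fix $M$ so that the right side is at most $1/2$. Expand each factor of $GU^k$,
and collect the terms according to the union of their polymers. Applying the
Harnack inequality to the first factor gives (a).

The bounds just proved dominate $e^{6\kappa|Y|}|U_Y(x,y)|$ by kernels that do
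not depend on $D$ and whose sum is at most
$C\rho^{-2}[1+\log_+(\rho/(1+|x-y|))]$. The $k$th power of this sum is at most
$C2^{-k}\rho^{-2}$ pointwise for $k\ge2$. This gives (b). It also bounds the
terms with $k\ge2$ in
\[ \log\det\cG^{-1}=\log\det G^{-1}-\sum_{k\ge1}k^{-1}\,{\rm tr}\,U^k . \]
Expand $\log\det G^{-1}$ and ${\rm tr}\,U$ in paths starting at $x\in b$, and
put the terms with $Y=b^+$ into $n_b$. The remaining paths leave $b^+$. The
proof of (\ref{major}) shows that they contribute $O(\rho^{-2})$ for each $x$,
even with the factor $e^{6\kappa|Y|}$. This gives (c). \qed

\section{Change of Scale} \label{scalesec}

In this section we construct one step of the renormalization group. The cutoff
$\ell$ is fixed. For $j\ge1$ and a number $s_j$, to be chosen, let
\begin{equation} \label{block}
 Z_j(D;\xi)=\int Z_0(D;\phi)\exp\Big\{-a\sum_b
  [\bar\xi_b-s_jQ_j\bar\phi(b)][\xi_b-s_jQ_j\phi(b)]\Big\}.
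\end{equation}
The integral is over $\phi$, and the sum is over any finite set of blocks
covering $D$. At level zero, $\xi=\phi$ and $s_0=1$. Let $Z_j^0$ be the same
quantity with $\eps=m=0$ and $s_j=1$. The ratio $Z_j/Z_j^0$ involves only the
blocks that meet $D$. For $j\ge1$,
\begin{equation} \label{S}
 Z_j^0=\det\cG_j^{-1}\;e^{-\bar\xi S_j\xi},\qquad
 S_j=a-a^2Q_j\cG_jQ_j^T=[a^{-1}+Q_j(-\Delta_D)^{-1}Q_j^T]^{-1}.
\end{equation}

It is convenient to speak of anticommuting Gaussian integrals as if they were
expectations. Then $\xi$ is $s_jQ_j\phi$ plus independent noise of variance
$1/a$. Let $\theta=s_{j+1}/s_j$. The field $\xi'$ of level $j+1$ is obtained by
averaging $\theta\xi$ over the larger blocks and adding noise of variance
$(1-\theta^2L^{-2})/a$, or $1/a$ if $j=0$.

In the free case with $\theta=1$, the field $\phi$ given $\xi'$ has mean
$a\cG_{j+1}Q_{j+1}^T\xi'$ and covariance $\cG_{j+1}$. For $j\ge1$ and $x$ in
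the block $b$ of level $j+1$,
\[ \xi_x=Q_j\phi(x)+L^{-2}[\xi'_b-Q_{j+1}\phi(b)]+\mbox{noise}, \]
where the noise is independent of $(\phi,\xi')$ and independent for different
$b$. Hence $\xi=H\xi'+\psi$ for a matrix $H$ and a Gaussian field $\psi$
independent of $\xi'$. Lemma \ref{green}(a) expands both $H$ and the covariance
$\Gamma$ of $\psi$ over polymers of level $j+1$. We have
\begin{equation} \label{step}
 \frac{Z_{j+1}}{Z^0_{j+1}}(\xi')=
 \E_\psi\Big[\Big(\frac{Z_j}{Z_j^0}\,e^{-J}\Big)(H\xi'+\psi)\Big].
\end{equation}
Here $J$ accounts for the change in the averaging kernel when $\theta\ne1$. It
has one term for each block of level $j+1$ meeting $D$, and this term is
analytic in $\theta$ and vanishes at $\theta=1$.

A {\em bulk interaction} is a formal sum of nonconstant monomials that is
invariant under the symmetries of the block lattice. We make it a local family
by placing each monomial on a smallest polymer containing it. A {\em boundary
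family} is a local family without constant terms such that $F_Y(D)=0$ whenever
$[Y]\subset D$. An {\em interaction} is a pair $W=(W^\circ,W^\partial)$
consisting of one of each, with
\[ \|W\|_r=\|W^\circ\|_r+B^{-1}\|W^\partial\|_r . \]
The constant $B$ will be chosen last. We let $W(D)$ be the sum of the two
parts, with the variables of the blocks that miss $D$ set to zero. The local
families $F$ that arise below have symmetric sums when $D=\Z^2$. After
constants are removed, such a family defines an interaction with bulk part
$\sum_YF_Y(\Z^2)$ and boundary part $F_Y(D)-F_Y(\Z^2)$, where the last term is
given the signs prescribed by the twist. These parts have norms at most
$\|F\|_r$ and $2\|F\|_r$. (If $o\in[Y]$, any discrepancy of signs is put in
the boundary part.)

We now define three coefficients of a bulk interaction. If its quadratic part
is $\sum\sigma(d)\bar\xi_x\xi_{x+d}$, let $\zeta=-\frac12\sum\sigma(d)d_1^2$.
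For a polynomial $F$, let $F'$ be the coefficient of $u\bar u$ in
$F(\xi+u,\bar\xi+\bar u)$, where $u,\bar u$ are constant anticommuting fields.
For a monomial, $F'$ is up to sign the product of the successive differences of
its $\xi$'s and of its $\bar\xi$'s. Differences have a well defined expectation
$\E_j$ under the free field of level $j$ in the whole plane. Define $\mu(F)$
and $g(F)$ by
\[ \E_jF'(\xi_x+vx_1,\bar\xi_x+\bar vx_1)=-\mu(F)+g(F)\,\bar vv, \]
where $v,\bar v$ anticommute. For a bulk interaction we take the value per
block, and for an interaction we use its bulk part. For example,
\[ p=\sum_x\bar\xi_x\xi_x,\qquad
 \cO=\sum_x\xi_x\bar\xi_x\,\nabla\bar\xi_x\cdot\nabla\xi_x
   =-\sum_{{\rm edges}\ xy}\xi_x\bar\xi_x\xi_y\bar\xi_y \]
have $\mu(p)=1$, $g(p)=0$, and $g(\cO)=1$. Order the variables of a monomial
along a tour of its polymer $Y$ and apply the Gram inequality to the
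differences. This shows that if the degree is $k$,
\begin{equation} \label{gram}
 |\mu|+|g|\le C^ke^{\kappa|Y|/2}.
\end{equation}

\begin{proposition} \label{rg}
The constants $L,h,B$ can be chosen so that the following holds, uniformly in
$j\ge0$. On a ball about zero in the norm $\|\cdot\|_\kappa$ there is an
analytic map $W\mapsto(\theta,W',E')$. Here $W'$ is an interaction of level
$j+1$ with $\zeta(W')=0$, and $E'$ is a local family of numbers that vanishes
on polymers missing $D$. We have
\[ |\theta-1|+\|W'\|_{2\kappa}+\|E'\|_{2\kappa}\le C\|W\|_\kappa, \]
and for $(j+1)$-domains, $Z_j=Z_j^0e^{-W}$ implies
$Z_{j+1}=Z_{j+1}^0e^{-E'-W'}$. The linear part $\cL$ of $W\mapsto W'$ satisfies
$\mu(\cL W)=L^2\mu(W)$, $g(\cL W)=g(W)$, and
\begin{equation} \label{contract}
 \|\cL W\|_{2\kappa}\le\tfrac12\|W\|_\kappa\qquad
 \mbox{if }\ \mu(W)=g(W)=\zeta(W)=0 .
\end{equation}
\end{proposition}

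The main part of the proof is the next lemma, in which $L$ is large and $C$
does not depend on $L$ or $h$. In norms, the variables $\psi$ are given weight
$h/2$.

\begin{lemma} \label{subst}
Let $F$ be a local family of level $j$, and let $D$ range over $(j+1)$-domains.

(a) $F(H\xi'+\psi)$ is the sum of a local family of level $j+1$ with
$4\kappa$-norm at most $CL^2\|F\|_\kappa$.

(b) If $F$ is a boundary family, so is $F(H\xi')$, and its $4\kappa$-norm is at
most $CL^{-1/2}\|F\|_\kappa$.

(c) The bound in (b) also holds for $D=\Z^2$ if $F$ is a bulk interaction whose
quadratic part has $\mu=\zeta=0$ and whose quartic part has $g=0$.
\end{lemma}

{\bf Proof.} (a) Take a monomial of degree $k$ on a polymer $Y$ with $|Y|=t$.
Choose, in one of $2^k$ ways, the variables to be replaced by $H\xi'$; the
others become $\psi$. Take a tour of $Y$ with at most $2t$ steps, and cut it
into at most $1+2t/L$ arcs of at most $L$ steps. Assign each chosen variable to
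the arc that first visits it. By anticommutation, the product is unchanged if
each $\xi$ on an arc, except the first, is replaced by its difference with the
preceding one. Do the same for $\bar\xi$. The lengths $d$ of all these
differences sum to at most $4t$.

On each arc, expand $H$ by Lemma \ref{green}(a), taking $b$ to be the block of
level $j+1$ where the arc starts. Give each term of this expansion the weight
$e^{6\kappa|\cdot|}$ of its polymer. Then a first variable has total norm at
most $Ch$. By Lemma \ref{reg}(a), a difference has total norm at most
\[ Ch(d/L)^{1/2}\le ChL^{-1/2}e^{\kappa d/16}\le(h/2)e^{\kappa d/16}. \]
The new polymer $Y'$ is the union of the polymers of these terms and the blocks
meeting $Y$, of which there are at most $C(1+t/L)$. The total norm, with weight
$e^{6\kappa|Y'|}$, is therefore at most
\[ 2^k\,C^{1+t/L}e^{\kappa t/4}(h/2)^k\le Ce^{\kappa t/2}h^k . \]
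A block of level $j+1$ contains $L^2$ blocks of level $j$. The spare factor
$e^{-2\kappa|Y'|}$ pays for the sum over the position of $Y$ relative to a given
block of $Y'$. This proves (a). It also shows that the polymers with $t>L/2$
contribute at most $CL^2e^{-\kappa L/4}\|F\|_\kappa$. So in (b) and (c) we may
assume that there is one arc.

(b) Since $Y\subset Y'$, the result is a boundary family. Fix $b$, the degree
$k$, and one term of the expansion of $H$ for each of the $k$ variables. These
determine $Y'$. Fix $D$ also. The $k-2$ differences contribute at most
$(CL^{-1/2})^{k-2}e^{\kappa t/4}$ times their numbers $q$. Let $f(x)$ be the
term of $H$ used for one of the two first variables. If $F_Y(D)\ne0$, then each
block of $Y$ is within $t$ blocks of $\Z^2\setminus D$. Hence, by Lemma
\ref{reg}(b),
\[ \sum_Y|F_Y(D)|\,e^{\kappa|Y|/4}\max_{x\in Y}f(x)^2
 \le C\|F\|_\kappa\sum_te^{-\kappa t/2}t^5L^{-1/2}q^2
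 \le CL^{-1/2}q^2\|F\|_\kappa, \]
where the sum is over the $Y$ whose arc starts in $b$. (The part of $H$ with
the factor $L^{-2}$ contributes only $CL^{-2}q^2\|F\|_\kappa$.) Apply the
Cauchy--Schwarz inequality to the two first variables, and then sum over the
terms and over $k$.

(c) By Lemma \ref{reg}(c), a difference now contributes a factor $Cd/L$. A
monomial of degree at least six has at least four differences, so these
monomials contribute $CL^{-2}\|F\|_\kappa$ in all. A quartic monomial has the
form
\[ \pm\,\xi_x\bar\xi_y(\bar\xi_{y+d}-\bar\xi_y)(\xi_{x+d'}-\xi_x). \]
Replace it by
$\pm\xi_x\bar\xi_x(d\cdot\nabla\bar\xi_x)(d'\cdot\nabla\xi_x)$. After the
substitution the error is at most $Ct^3L^{-5/2}h^4$, which is acceptable after
multiplication by $L^2$. The sum of the replacements is determined by the
values of the quartic part on affine fields. By symmetry it is $g\cO=0$. Since
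$\sum\sigma(d)=0$, the quadratic part equals
$-\frac12\sum\sigma(d)(\bar\xi_{x+d}-\bar\xi_x)(\xi_{x+d}-\xi_x)$. We replace
each difference by $d\cdot\nabla$, with the same relative error. These
replacements sum to $\zeta\sum\nabla\bar\xi_x\cdot\nabla\xi_x=0$. \qed

{\bf Proof of Proposition \ref{rg}.} In (\ref{step}), let $F$ be the local
family for $(W+J)(H\xi'+\psi)$. Write $e^{-F}=\prod_Y[1+(e^{-F_Y}-1)]$. By
Wick's formula, $\E_\psi$ is the operator
\[ \prod_{x,y,Y}[1+\Gamma_Y(x,y)\,\partial_{\bar\psi_y}\partial_{\psi_x}] \]
followed by setting $\psi=0$, where $\Gamma_Y$ are the terms of the expansion
of $\Gamma$. Each derivative has norm at most $2/h$. Multiply out both
products. If $h$ is large compared with $L$, and $W$ and $\theta-1$ are small,
then Lemma \ref{cluster} applies with $r=2\kappa$. Its indices are the factors
$e^{-F_Y}-1$ and the triples $(x,y,Y)$. This gives $E'$ and $W'$ as bounded
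analytic functions of $(W,\theta)$ which vanish at $(0,1)$.

The term of $W'$ that is linear in $W$ is the nonconstant part $\cT W$ of
$\E_\psi W(H\xi'+\psi)$. For the free field, changing $\theta$ is equivalent to
dividing $\Delta$ by $\theta^2$. So the bulk term linear in $\theta^2-1$ is
$-(\theta^2-1)\tilde S$, where $\tilde S=\bar\xi'(S_{j+1}-S_{j+1}^2/a)\xi'$ is
the Dirichlet energy of the conditional mean of $\phi$. By (\ref{S}) and Lemma
\ref{green}, $\tilde S$ has $\zeta=1$ and $\mu=g=0$, and its norm is at most
$Ch^2$ with $C$ independent of $L$. The implicit function theorem now gives
$\theta(W)$ with $\zeta(W')=0$, and the bulk part of $\cL W$ is
\[ (\cT W)^\circ-\zeta(\cT W)\tilde S . \]
Its norm is at most $C\|(\cT W)^\circ\|_{2\kappa}$, with $C$ independent of $L$
and $h$.

In the plane, an affine function $f$ is the conditional mean of $\phi$ given
$\xi'=Q_{j+1}f$. So $H$ preserves constants and divides slopes by $L$. Also,
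$\E_{j+1}\E_\psi=\E_j$ on functions of differences, as one sees by adding a
mass and letting it tend to zero. This gives the formulas for $\mu(\cL W)$ and
$g(\cL W)$.

Suppose that $\mu(W)=g(W)=\zeta(W)=0$. By (\ref{gram}), we can subtract from
$W^\circ$ multiples of $p$ and $\cO$, of norm at most
$Ch^{-2}\|W^\circ\|_\kappa$, so that Lemma \ref{subst}(c) applies. The terms of
$\cT$ that contain a factor $\Gamma$ have operator norm at most $C(L)h^{-2}$.
Hence $\cL$ maps bulk to bulk, and boundary to boundary, with norm at most
$CL^{-1/2}+C(L)h^{-2}$. It maps bulk to boundary with norm at most $C(L,h)$,
and it does not map boundary to bulk. Choosing $L$, then $h$, and then $B$
gives (\ref{contract}). \qed

From now on $M,\kappa,L,h,B$ are fixed, and constants may depend on them. At
level zero $\mu(\cO)=1$. Define
\[ p_0=p,\qquad e_0=\cO-p,\qquad p_{j+1}=L^{-2}\cL p_j,\qquad e_{j+1}=\cL e_j . \]
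Then $(\mu,g,\zeta)$ equals $(1,0,0)$ for $p_j$ and $(0,1,0)$ for $e_j$.
Applying (\ref{contract}) to $p_j-p$ and to $e_j-\cO+\mu(\cO)p$ shows that
$\|p_j\|_{2\kappa}$ and $\|e_j\|_{2\kappa}$ are bounded.

\section{Spanning Forests} \label{forestsec}

In this section we compute the leading nonlinear terms. For $W=\mu p_j+ge_j$,
define bounded sequences $\eta_j,\alpha_j,\beta_j,k_j$ by
\begin{align*}
 \theta^2&=1+\eta_jg+O(|\mu|+|g|^2),\\
 \mu(W')&=L^2\mu(1-\alpha_jg)+k_jg^2+O(|\mu|^2+|g|^3),\\
 g(W')&=g-\beta_jg^2+O(|\mu|^2+|\mu g|+|g|^3).
\end{align*}

\begin{lemma} \label{coeff}
Let $\tau=(\log L)/2\pi$. Then
\[ \sum_{j<n}\eta_j=\tau n+O(1),\qquad \sum_{j<n}\alpha_j=2\tau n+O(1),\qquad
   \sum_{j<n}\beta_j=3\tau n+O(1). \]
\end{lemma}

{\bf Proof.} Call the three sums $\eta,\alpha,\beta$; each is $O(n)$. Let
$V=L^{2n}$ and $k=\sum_jk_jL^{-2j-2}$. Iterate Proposition \ref{rg}, starting
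from
\[ W_0=mp_0+ge_0,\qquad m=u/V-kg^2 . \]
We only consider Taylor coefficients in $(u,g)$ up to second order, and
$O(\cdot)$ refers to coefficients bounded uniformly in $n$. By the choice of
$k$, the coefficient of $g^2$ in $\mu(W_j)$ is bounded. By (\ref{contract}),
$W_j=\mu(W_j)p_j+g(W_j)e_j+O(u^2+g^2)$ for $j\le n$. Also,
\[ \mu(W_n)=u-\alpha ug+O(u^2+g^2),\qquad g(W_n)=g-\beta g^2+O(u^2+g^2), \]
and $s_n^2=1+\eta g+O(u)$ to first order.

Now carry out the same steps, with the same $s_j$, on the torus of side $L^n$.
The matrices $H$ and $\Gamma$ are the periodizations of those in the plane. So
the expansions at level $j$ agree with those in the plane, except for polymers
of size at least $cL^{n-j}$. The discrepancy created at this level is
$O(\exp\{-cL^{n-j}\})$ relative to $W_j$, and it grows by a bounded factor in
each later step. At level $n$ there is a single block, and we get
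\[ Z_n(\xi)=Z_n^0(0)\,e^{-E}(1-\omega\bar\xi\xi),\qquad
 \omega=c_1\mu(W_n)+c_2g(W_n)+O(u^2+g^2), \]
for some bounded $c_1,c_2$. Each level contributes to $E$ a bounded coefficient
per block. Hence for $u=0$ we have $E=(k'V+O(1))g$ to first order, where $k'$
does not depend on $n$.

Let $Z=\int e^{\bar\phi\Delta\phi-W_0}$ on the torus, and let $Z^*$ be the same
integral with $Q_n\phi\,Q_n\bar\phi$ inserted. From (\ref{block}),
\begin{equation} \label{torus}
 Z_n(0)=Z+as_n^2Z^*,\qquad \frac1\omega=\frac1a+s_n^2\frac{Z^*}Z .
\end{equation}
These integrals count spanning forests \cite{CJSSS}. Indeed, expand $e^{-W_0}$
and apply the all-minors matrix-tree theorem. Each tree $T$ is rooted at a
vertex, with weight $m-g$, or at an edge, with weight $g$. The exception is a
tree containing the two inserted variables, which has no root. Therefore
\[ Z=\sum_F\prod_{T\in F}(m|T|-g),\qquad
 Z^*=\sum_F\sum_{T\in F}\frac{|T|^2}{V^2}\prod_{T'\in F\setminus\{T\}}(m|T'|-g). \]
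Divide both by the number of spanning trees. With this normalization, let $f$
be the number of forests $\{T,T'\}$ with two trees, and let $q$ be the sum of
$|T||T'|/V^2$ over them. By Kirchhoff's formula, $2q$ is the average effective
resistance. So $q$ is the diagonal value of the mean zero Green's function of
the torus, and $q=\tau n+O(1)$. With $y=mV$,
\[ Z=(y-g)(1-fg)+qy^2+\cdots,\qquad Z^*=1-(f-2q)g+qy+\cdots, \]
and hence, to second order,
\[ Z/Z^*=u-g-kVg^2+q(2g^2-ug). \]
Compare this with the second formula in (\ref{torus}). The linear terms give
$c_1=1$ and $c_2=-1$. The quadratic terms give
\[ \alpha-\eta=q+O(1),\qquad \beta-\eta=2q-kV+O(1). \]
Since $\beta-\eta=O(n)$, we must have $k=0$.

It remains to find $\eta$. The insertion in $Z^*$ restricts $\phi$ to have mean
zero. Its covariance is then $q$ on the diagonal and $q-(1-V^{-1})/4$ at
neighbors. By Wick's formula, $e_0$ has expectation $q+V/8+O(1)$. For $u=0$,
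the first formula in (\ref{torus}) now gives $\eta-q-V/8=-k'V+O(1)$. Since
$\eta=O(n)$, this forces $\eta=q+O(1)$. \qed

\section{Long Cycles} \label{longsec}

We now raise the cutoff together with the scale. Let $\delta=\eps^{2/5}$, so
that
\[ \delta^3\ll\eps\ll\delta^2\ll\sqrt\eps\ll\delta . \]
At level $j$ we use $\mu=\mu(W_j)$ as the parameter in place of $m$.

\begin{proposition} \label{main}
There is an $A<\infty$ such that the following holds for all small $\eps>0$ and
all $j\ge1$. There are functions $m_j,s_j,W_j,E_1,\ldots,E_j$ of $\mu$, analytic
for $|\mu|\le\delta$, real for real $\mu$, and continuous in $\eps$, with
$|m_j|\le\delta$. If $m=m_j(\mu)$ and $\ell=\ell_j$, then for every $j$-domain,
\begin{equation} \label{form}
 Z_j=Z_j^0\exp\{-W_j-E_1-\cdots-E_j\}.
\end{equation}
Here $E_i$ is a local family of numbers at level $i$, vanishing on polymers
that miss $D$, with $\|E_i\|_\kappa\le C\delta$ and
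$\|E_j\|_{2\kappa}\le C\delta$. We have $\mu(W_j)=\mu$ and $\zeta(W_j)=0$. Let
$g_j$ be the value of $g(W_j)$ at $\mu=0$, and let $T_j=1/m_j'(0)$. Then $T_j>0$,
and
\begin{equation} \label{hyp}
\begin{array}{ll}
 \|W_j-\mu p_j-g(W_j)e_j\|_{2\kappa}\le A\delta^2,\qquad &
 |g(W_j)-g_j|\le A\delta^2,\\[1ex]
 |\log(T_jm_j'(\mu))|\le A\delta, & |g_j|\le A\sqrt\eps .
\end{array}
\end{equation}
\end{proposition}

The proof is by induction on $j$, for all small $\eps$ at once. In the next
three lemmas we assume the proposition at level $j$. Their constants do not
depend on $A$, since $\|W_j\|_{2\kappa}\le C\delta$ once $\eps$ is small in
terms of $A$. A {\em box} is a square, made of blocks of level $j$, with side
at most $10\ell_{j+1}$. We will use the following observation several times.
The terms of $E_1,\ldots,E_j$ whose polymers meet a given box and have diameter
at least $\rho_j$ have total size at most
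\begin{equation} \label{far}
 C\delta\sum_{i\le j}L^{2(j-i)}\exp\{-\kappa L^{j-i}\}\le C\delta .
\end{equation}

\begin{lemma} \label{box}
If the $j$-domain $D$ is contained in a box, then
\begin{equation} \label{ZD}
 Z(D)=\det(-\Delta_D)\exp\{-E_1(D)-\cdots-E_j(D)+O(\delta)\}.
\end{equation}
Every box is subcritical for $-\delta\le\mu\le\delta$.
\end{lemma}

{\bf Proof.} Integrate (\ref{form}) over $\xi$. There are boundedly many
variables, and their free covariance $S_j^{-1}$ is bounded by (\ref{S}). This
gives (\ref{ZD}), and in particular $Z(D)\ne0$. Now decrease $\eps$ to zero,
keeping $\mu/\delta$ fixed. We arrive at $\eps=m=0$, and then we increase $m$
to infinity. Along this path the activities are nonnegative and $Z(D)\ne0$.
\qed

\begin{lemma} \label{mass}
Let $\Lambda$ be a box and $-\delta\le\mu\le\delta$.

(a) The clusters in $\Lambda$ of diameter greater than $\ell_j$ have total mass
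at most $C$. The sum of $w_\Lambda(\gamma)$ over the cycles of diameter greater
than $\ell_j$ is at most $C$.

(b) Suppose that $\Lambda$ contains
$D=[-20\ell_j,20\ell_j]^2\setminus[-10\ell_j,10\ell_j]^2$. Then the sum of
$w_\Lambda(\gamma)$ over the cycles in $D$ surrounding $o$ is at least $c$.
\end{lemma}

{\bf Proof.} (a) Let $A_1,A_2$ be parallel lattice lines at distance at least
$\ell_j/4$. The mass of the clusters meeting both is
\begin{equation} \label{cross}
 \log\frac{Z(\Lambda\setminus A_1)\,Z(\Lambda\setminus A_2)}
          {Z(\Lambda)\,Z(\Lambda\setminus(A_1\cup A_2))}.
\end{equation}
All four sets are $j$-domains, so we can use (\ref{ZD}). The determinants give
the random walk loop measure of the loops in $\Lambda$ meeting both lines,
which is bounded. A term of $E_i$ cancels unless its polymer meets both lines,
so these terms contribute $O(\delta)$ by (\ref{far}). Every cluster of diameter
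greater than $\ell_j$ meets both lines in one of boundedly many such pairs.
This proves the first statement.

Now set $\lambda_\gamma=0$ for the cycles of diameter greater than $\ell_j$.
This removes only clusters of the kind just considered, so it multiplies
$Z(\Lambda)$ by at most $e^C$. Writing $0=-1+1$, we see that the factor equals
$\sum_{\cC}w_\Lambda(\bigcup\cC)$, over the sets $\cC$ of disjoint long cycles.
All these terms are positive, and the second statement follows.

(b) Twisting $D$ multiplies $\det(-\Delta_D)$ by $e^{2x}$, where $x$ is the
loop measure of the loops in $D$ with odd winding number about $o$. By the
invariance principle for bridges, $x\ge c$. A term of $E_i$ changes only if its
polymer $Y$ meets $D$ and $o\in[Y]$. So by (\ref{far}) and (\ref{ZD}), twisting
multiplies $Z(D)$ by at least $1+c$. Writing $1=-1+2$, we see that this factor
equals
\[ \sum_{\cC}2^{|\cC|}w_D\big({\textstyle\bigcup}\,\cC\big)
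   \le\exp\Big\{2\sum_\gamma w_\Lambda(\gamma)\Big\}, \]
where only cycles in $D$ surrounding $o$ appear. \qed

\begin{lemma} \label{insert}
Let $|\mu|\le\delta/2$. For $(j+1)$-domains, raising $\ell$ from $\ell_j$ to
$\ell_{j+1}$ multiplies $Z_j$ by $e^{-F}$, where $F$ is a local family,
analytic in $\mu$, with $\|F\|_\kappa\le C\eps$. If $\mu$ is real, then
$g(F)\ge c\eps$.
\end{lemma}

{\bf Proof.} By (\ref{fermion}) and (\ref{block}), the factor is
\begin{equation} \label{gas}
 \sum_{\cC}\eps^{|\cC|}\,\frac{Z_j(D\setminus\bigcup\cC;\xi)}{Z_j(D;\xi)},
\end{equation}
over the sets of disjoint cycles in $D$ with diameters in
$(\ell_j,\ell_{j+1}]$. Each $D\setminus\bigcup\cC$ is a $j$-domain. By Lemma
\ref{green} and (\ref{form}), for all $j$-domains we can write
\[ Z_j(D;\xi)=\exp\{n(D)-K(D)\}. \]
Here $K$ is a local family of level $j$ with $\|K\|_{2\kappa}\le C$. The number
$n(D)$ collects the $n_b$ and the terms of the $E_i$ with fewer than $L^{j-i}$
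blocks; the larger terms go into $K$, as in (\ref{far}). We have no bound on
$n(D)$, but each of its terms depends on $D$ only in a set of diameter at most
$3\ell_j$.

For each cycle $\gamma$ in (\ref{gas}), take a box $\Lambda$ of radius about
$3\ell_{j+1}$ centered at a block that meets $\gamma$. Let $\hat w(\gamma)$ be
the value of $w_\Lambda(\gamma)$ at $\mu=-\delta$. We claim that for every
$j$-domain $D$ containing $\gamma$,
\begin{equation} \label{apriori}
 |\exp\{n(D\setminus\gamma)-n(D)\}|\le C\hat w(\gamma).
\end{equation}
To see this, we may replace $D$ by $D\cap\Lambda$. For $j$-domains in
$\Lambda$, (\ref{S}) and (\ref{ZD}) show that $|Z(D)|$ is comparable to
$|e^{n(D)}|$. So the left side of (\ref{apriori}) is comparable to
$|w_{D\cap\Lambda}(\gamma)|$. By (\ref{hyp}),
${\rm Re}\,m_j(\mu)\ge m_j(-\delta)$, and hence $|z|$ is at most its value at
$\mu=-\delta$. The claim now follows from (\ref{w}). By Lemma \ref{mass}(a), the
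sum of $\hat w(\gamma)$ over the cycles meeting a given block is at most $C$.

In (\ref{gas}), write
$\exp\{K_Y(D)-K_Y(D\setminus\bigcup\cC)\}=1+f_Y$, and multiply out. Note that
$f_Y=0$ unless $Y$ meets a cycle of $\cC$, and that
$|f_Y|\le C\sup_D|K_Y(D)|$. Attach each chosen $Y$ to the first cycle of $\cC$
that it meets, in some translation invariant order. We apply Lemma
\ref{cluster} with $r=\kappa$. An index is a cycle together with a set of
attached polymers. Its polymer is the union of these and the blocks within
distance $3\ell_j$ of the cycle. We put $\Phi(I)=0$ if $I$ does not arise from
(\ref{gas}). Removing the cycles one at a time and using (\ref{apriori}), we
may take the weights
\[ C\eps\,\hat w(\gamma)\prod_YC\sup_D|K_Y(D)|. \]
The sum in the hypothesis of Lemma \ref{cluster} is then at most $C\eps$. By
analyticity in the explicit factor $\eps$ of (\ref{gas}), we get
$\|F\|_\kappa\le C\eps$ and
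\[ F=-\eps\sum_\gamma\frac{Z_j(D\setminus\gamma;\xi)}{Z_j(D;\xi)}+O(\eps^2). \]

It remains to estimate $g(F)$, so let $D=\Z^2$ and let $\mu$ be real. Let
$R_\gamma(\xi)$ be the ratio in the last formula with $Z_j^0$ in place of
$Z_j$. This is the free conditional expectation of $1_\gamma$ given $\xi$. By
(\ref{form}), the actual ratio is
\[ u_\gamma\,[R_\gamma(\xi)/R_\gamma(0)+O(\delta)], \]
where the error is bounded in norm with the weights $e^{\kappa|Y|}$. The number
$u_\gamma$ is positive, and it is comparable to $w_\Lambda(\gamma)$ by the
proof of (\ref{apriori}). By Lemma \ref{mass}, it suffices to show that
$-g(R_\gamma)/R_\gamma(0)$ is nonnegative for all $\gamma$, and is at least $c$
for the cycles in Lemma \ref{mass}(b).

As in the proof of Proposition \ref{rg}, we can compute $g(R_\gamma)$ from
$1_\gamma$, using the slope $v/\rho_j$. Let $\Sigma$ be the covariance matrix,
under $(-\Delta)^{-1}$, of the $|\gamma|-1$ successive differences of $\phi$
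along $\gamma$. Let $d$ be the vector of the corresponding differences of
$x_1/\rho_j$. The expectation of $1_\gamma'$ is
$\det\Sigma\cdot(1-\bar vv\,d^T\Sigma^{-1}d)$. Hence
\[ -g(R_\gamma)=\det\Sigma\;\sup_q
   \frac{[\sum_xq(x)x_1/\rho_j]^2}{\langle q,(-\Delta)^{-1}q\rangle}\ge0, \]
where $q$ ranges over the nonzero functions on $\gamma$ with sum zero.

A cycle in Lemma \ref{mass}(b) meets every column with $|x_1|\le10\ell_j$.
Choose one of its points in each such column. Let $q_+$ and $q_-$ be uniform on
the last $\rho_j$ and the first $\rho_j$ of these points. By the logarithmic
asymptotics of the potential kernel, $q_+-q_-$ has bounded energy, so the
supremum is at least $c$. Finally, $R_\gamma(0)$ is the determinant of $\cG_j$
restricted to $\gamma$. This is the determinant of $\cG_j$ on the successive
differences, multiplied by the minimum of $\langle q,\cG_jq\rangle$ over
functions $q$ on $\gamma$ with sum one. The first factor is at most
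$\det\Sigma$, because $\cG_j\le(-\Delta)^{-1}$. The second is at most
$\langle q_+,\cG_jq_+\rangle\le C$, by Lemma \ref{green}(b). \qed

{\bf Proof of Proposition \ref{main}.} To start, let $m_0(\mu)=\mu$,
$W_0=\mu p_0$, and $F=-\eps\sum1_\gamma$, summed over the cycles of diameter at
most $\ell_1$. Then (\ref{hyp}) holds for $j=0$, and $\|F\|_\kappa\le C\eps$.
For $j\ge1$, take $F$ from Lemma \ref{insert} and add its constant terms to
$E_j$. In both cases apply Proposition \ref{rg} to $W_j$ plus the nonconstant
part of $F$. This interaction is $\mu p_j+g_je_j+O(A\delta^2)$, and its
coefficient $\mu(\cdot)$ is $\mu+O(\eps)$. So the new parameter is
\[ \mu'=L^2\mu(1-\alpha_jg_j)+k_jg_j^2+k_j'\mu^2+O(\eps),\qquad|\mu|\le\delta/2, \]
with $k_j'$ bounded. By Cauchy's estimate, for $|\mu|\le\delta/4$,
\begin{equation} \label{deriv}
 d\mu'/d\mu=L^2[1-\alpha_jg_j+O(|\mu|+\eps^{3/5})].
\end{equation}
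We can therefore solve for $\mu$ when $|\mu'|\le\delta$, and
\begin{equation} \label{back}
 \mu=L^{-2}\mu'+O(\delta^2).
\end{equation}
Set $m_{j+1}(\mu')=m_j(\mu)$, $s_{j+1}=\theta s_j$, $W_{j+1}=W'$, and
$E_{j+1}=E'$. Then (\ref{form}) holds at level $j+1$.

By (\ref{contract}), the first quantity in (\ref{hyp}) is now at most
$A\delta^2/2+C\delta^2$. Since $|\mu|\le2\delta/L^2$, the Schwarz lemma bounds
the second by $4AL^{-2}\delta^2+C\delta^2$. With (\ref{deriv}), it bounds the
third by $4AL^{-2}\delta+C\delta$. Here $C$ does not depend on $A$ when $\eps$
is small, so these three estimates are reproduced if $A$ is large.

For the last estimate, take $\mu'=0$. Then $\mu=O(\delta^2)$, and the Schwarz
lemma gives $g(W_j)=g_j+O(A\delta^3)$. Hence
\[ g_{j+1}=g_j-\beta_jg_j^2+r_j\eps+o(\eps), \]
uniformly in $j$, where $|r_0|\le C$ and $c\le r_j\le C$ for $j\ge1$. Let
\[ \tilde g_j=g_j+g_j^2\sum_{i<j}(\beta_i-3\tau). \]
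The sum is bounded by Lemma \ref{coeff}, and we get
\[ \tilde g_{j+1}=\tilde g_j-3\tau\tilde g_j^2+r_j\eps+o(\eps),\qquad\tilde g_0=0 . \]
The increments are $O(\eps)$. For $j\ge1$, they are at least $c\eps$ when
$|\tilde g_j|$ is less than a small multiple of $\sqrt\eps$, and they are
negative when it exceeds a large multiple. Therefore, with constants
independent of $A$,
\begin{equation} \label{gflow}
 -C\eps\le g_j\le C\sqrt\eps\ \ \mbox{ for all }j,\qquad
 g_j\ge c\sqrt\eps\ \ \mbox{ for }j\ge C/\sqrt\eps .
\end{equation}
This completes the induction. \qed

\section{Bound for the Walk} \label{walksec}

In this section we prove the theorems. The intervals $m_j([-\delta,\delta])$
are nested. Let $m_*$ be a common point and $z_*=1/(4+m_*)$. By (\ref{back}),
$m_*$ has parameter $\mu=O(\delta^2)$ at every level. By (\ref{deriv}) and
Section \ref{forestsec},
\[ T_{j+1}/T_j=L^2[1-\alpha_jg_j+O(\eps^{3/5})],\qquad
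 s_{j+1}^2/s_j^2=1+\eta_jg_j+O(\delta^2)\ \ \mbox{ at }m_* . \]
Since $g_{j+1}-g_j=O(\eps)$, summation by parts and Lemma \ref{coeff} allow us
to replace $\alpha_i$ by $2\tau$ and $\eta_i$ by $\tau$ in sums over $i<j$,
with error $O(\sqrt\eps+j\eps)$. So by (\ref{gflow}) there is a $c_0>0$ such
that
\begin{equation} \label{T}
 T_j\le C\rho_j^{2-c_0\sqrt\eps},\qquad
 c\rho_j^{c\sqrt\eps}\le s_j^2\le C\rho_j^{C\sqrt\eps}\ \ \mbox{ at }m_* .
\end{equation}
Let $z_j'$ and $z_j$ be the values of $z$ at $\mu=-\delta/2$ and $\mu=-\delta$.
By (\ref{hyp}), both $\log(z_j'/z_*)$ and $\log(z_j/z_j')$ are comparable to
$\delta/T_j$.

Let $\Lambda$ be one block of level $j$. Every cycle in it has weight
$\lambda$, and it is subcritical for real $|\mu|\le\delta$. Compute the
normalized integral of $\xi\bar\xi Z_j(\Lambda;\xi)$ from (\ref{block}) and
from (\ref{form}). This gives
\begin{equation} \label{two}
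 z\,s_j^2\rho_j^{-4}\sum_{x,y\in\Lambda}G_\Lambda(x,y)
  =Q_j(-\Delta_\Lambda)^{-1}Q_j^T+O(\delta),
\end{equation}
and the right side lies between two positive constants. Each $\theta$ is
$1+O(\delta)$, so $s_j^{-2}\le\rho_j$. A path of diameter less than $\rho_j$
has a translate in $\Lambda$. Taking $z=z_j$, we find that for paths of $n$
steps from the origin,
\begin{equation} \label{confine}
 \sum_{\diam(\omega)<\rho_j}\lambda^{N(\omega)}
  \le C\rho_j^5\,z_*^{-n}\exp\{-c\delta n/T_j\}.
\end{equation}

We need a matching lower bound on $c_n$. This takes an argument, since the
weights are not submultiplicative \cite{Hel}.

\begin{lemma} \label{lower}
For all $n\ge2$, $c_n\ge z_*^{-n}\exp\{-C_\eps(\log n)^2\}$.
\end{lemma}

{\bf Proof.} Let $\Lambda$ be a box of $M\times M$ blocks of level $j$, so that
all its cycles have weight $\lambda$. Let $f(z)=\sum f_kz^k$, with $f_k\ge0$, be
the mass (\ref{cross}) for two lines that divide $\Lambda$ into nearly equal
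thirds. Let $f^0(m)$ be the same mass for $\eps=0$.

As in Lemmas \ref{box} and \ref{mass}, $f-f^0(0)$ is a bounded analytic
function of $W_j$, plus terms of the $E_i$ of the kind estimated in
(\ref{far}). By (\ref{hyp}) and (\ref{back}),
$W_i=L^{2(i-j)}\mu p_i+O(\sqrt\eps)$ for $i\le j$. Up to $O(\sqrt\eps)$,
$E_{i+1}$ is the image of $W_i$ under the linear part of the map in Proposition
\ref{rg}. The terms linear in $\mu$ are thus the same as those obtained with
$\eps=0$ and $m=\mu\rho_j^{-2}$. Hence
\[ f=f^0(0)+\mu\rho_j^{-2}\,(f^0)'(0)+O(\sqrt\eps). \]
The random walk loops in $\Lambda$ that meet both lines and have at least
$\rho_j^2$ steps have measure at least $c$. So $(f^0)'(0)\le-c\rho_j^2$, and
therefore
\[ f(z_j')-f(z_*)\ge c\delta,\qquad f(z_j)\le C . \]
The terms with $k\le c'T_j$ contribute at most $Cc'\delta$ to this difference.
The terms with $k\ge C'T_j$ contribute at most $Ce^{-c\delta C'}$. So there is
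a $k=k(j)\in[cT_j,C_\eps T_j]$ with $f_kz_*^k\ge c_\eps/T_j$.

Let $b_k$ be the sum of $\lambda^{N(\omega)}$ over the paths of $k$ steps from
$0$ to $0$. The series $G_\Lambda(x,x)$ has the form $1/(1-X)$, where $X$ counts
first returns. So its coefficients dominate those of $\log G_\Lambda(x,x)$. By
(\ref{viennot}), $f_k\le|\Lambda|b_k$, and hence
$b_k\ge c_\eps k^{-C}z_*^{-k}$ for $k=k(j)$. The ratios $T_{j+1}/T_j$ lie
between $L^2/2$ and $2L^2$. So every $n$ is a sum of at most $C_\eps\log n$ of
the numbers $k(j)$ and a remainder of at most $C_\eps$. When a path returns to
its starting point, its whole past is erased. The weights of the corresponding
pieces therefore multiply, and the lemma follows. \qed

{\bf Proof of Theorem \ref{thm1}.} Let $\sigma=c_0\sqrt\eps$ and
$r=n^{1/2+\sigma/8}$, and choose $j$ with $r<\rho_j\le Lr$. By (\ref{T}),
$T_j\le Cn^{1-\sigma/4}$. By (\ref{confine}) and Lemma \ref{lower},
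\[ \Prob_n\{\diam(\omega)\le r\}\le\exp\{C_\eps(\log n)^2-c\delta n^{\sigma/4}\}. \]
This is at most $\exp\{-n^{\sigma/8}\}$ for large $n$. \qed

{\bf Proof of Theorem \ref{thm2}.} Taking $n<\rho_j\le Ln$ in (\ref{confine})
gives $c_n\le Cn^5z_*^{-n}$. With Lemma \ref{lower}, this shows that $z_c=z_*$.
The bounds on $\sum G_\Lambda(x,y)$ follow from (\ref{T}) and (\ref{two}) when
the side is $\rho_j$. They follow for other squares because $G_\Lambda$
increases with $\Lambda$.

By (\ref{viennot}), $\log G_{\Z^2}(0,0)$ is the mass of the clusters containing
the origin, when every cycle has weight $\lambda$. The clusters of diameter at
most $\ell_1$ have finite mass, by Lemma \ref{box}. Consider those with diameter
in $(\ell_j,\ell_{j+1}]$. Their mass only increases if we use the cutoff
$\ell_j$. Let $\sum f_kz^k$ now be the mass of all such clusters that meet a
fixed block of level $j$. By Lemma \ref{mass}(a), $\sum f_kz_j^k\le C$. A
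cluster of total length $k$ contains at most $k$ points. By translation
invariance, those containing the origin have mass at most
\[ \rho_j^{-2}\sum_kk\,f_kz_*^k\le C\rho_j^{-2}\,T_j/\delta
   \le C_\eps\,\rho_j^{-c_0\sqrt\eps}. \]
This is summable over $j$, and hence $G_{\Z^2}(0,0)<\infty$. \qed

\end{document}
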